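\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\e}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ch}{ch}
\title{On the set-theoretic complete intersection\\ question of Murthy}
\author{Claude}
\date{Autonomous unpublished manuscript}
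\begin{document}
\maketitle

\noindent{\bf Abstract}: {\it Murthy asked whether every local complete intersection in affine space is a set-theoretic complete intersection. We prove this in characteristic zero and in every dimension $d$, provided the codimension exceeds a bound depending only on $d$. In particular, every smooth affine variety of characteristic zero can be embedded in an affine space as a set-theoretic complete intersection. The same result holds for ideals that contain a monic polynomial, over any noetherian $\Q$-algebra.}

\section{Introduction}

A closed subscheme of codimension $c$ in affine space is a \emph{set-theoretic complete intersection} if its ideal has the same radical as an ideal with $c$ generators. Deciding which varieties have this property is one of the oldest problems about polynomial ideals. In 1975, M.~P.~Murthy posed it in the following form.

\begin{question}[Murthy \cite{Mu}]\label{Q}
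Let $k$ be a field. Is every local complete intersection in $\A^n_k$ a set-theoretic complete intersection?
\end{question}

The answer is yes for curves, by Ferrand \cite{Fe}, Szpiro \cite{Sz} and Mohan Kumar \cite{MK}. Boraty\'nski \cite{Bo} proved that it is yes whenever the conormal bundle is free. Results for surfaces, under hypotheses on the field or on the surface, are in \cite{BMS, Ly}; see \cite{MZ} for a recent account. In characteristic zero, we know of no published result that covers all smooth varieties of a given dimension $d\geq 2$, in any codimension.

Question \ref{Q} is the companion of Murthy's conjecture that $\mu(I)=\mu(I/I^2)$, where $\mu$ is the minimal number of generators. That conjecture is the subject of Mandal's article \cite{M3}, our starting point. The proofs proposed in \cite{F} and \cite{M3} contain a gap (see the erratum to \cite{F}, and \cite{M4}), and we do not use them. We do use the following earlier theorem, due to Mohan Kumar \cite{MK} for polynomial rings over fields and to Mandal \cite{M1} in general.

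\begin{theorem}[Mohan Kumar, Mandal]\label{MKM}
Let $R$ be a noetherian ring and $J\subset R[X]$ an ideal containing a monic polynomial. If $\mu(J/J^2)\geq \dim (R[X]/J)+2$, then $\mu(J)=\mu(J/J^2)$.
\end{theorem}

This says nothing about Question \ref{Q} when the conormal bundle is not free. The difficulty is to find a nilpotent thickening whose conormal bundle is free, and so to remove all the Chern classes. Our main theorem does this in every dimension.

\begin{theorem}\label{main}
For every $d\geq 1$ there is an integer $c(d)$ with the following property. Let $A$ be a ring, and $I\subset A$ a local complete intersection ideal of height $c\geq c(d)$ with $\dim A/I\leq d$. Assume that either
\begin{enumerate}
\item $A=k[X_1,\dots,X_n]$, where $k$ is a field of characteristic zero; or
\item $A=R[X]$, where $R$ is a noetherian $\Q$-algebra, and $I$ contains a monic polynomial.
\end{enumerate}
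Then $\sqrt I=\sqrt{(f_1,\dots,f_c)}$ for some $f_1,\dots,f_c\in I$.
\end{theorem}

\begin{corollary}\label{smooth}
Let $Z$ be a smooth affine variety of dimension $d\geq1$ over a field $k$ of characteristic zero. For $n\geq d+c(d)$, every closed embedding of $Z$ in $\A^n_k$ is a set-theoretic complete intersection. In particular, $k[Z]$ is the reduction of a complete intersection $k[X_1,\dots,X_n]/(f_1,\dots,f_{n-d})$.
\end{corollary}

Our proof gives no explicit value for $c(d)$, and it does not settle Question \ref{Q} in small codimension.

The source of these results is a form of Noether normalization for vector bundles. A projective $R$-module $P$ is \emph{weighted} if it comes with a finite decomposition $P=\bigoplus_\lambda P_\lambda$, indexed by positive rational numbers. We grade $\Sym_R(P)$ by putting $P_\lambda$ in degree $\lambda$. For $R$ smooth, we call $P$ \emph{balanced} if
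\[
\sum_\lambda \lambda^{-i}\ch_i(P_\lambda)=0\quad\text{in } CH^i(\Spec R)\otimes\Q\qquad\text{for all } i\geq 1 .
\]

\begin{theorem}\label{sop}
Let $\Spec R$ be a smooth affine variety over $\Q$ that is covered by open subsets of affine spaces. Let $P$ be a weighted projective $R$-module of rank $n$. The following are equivalent.
\begin{enumerate}
\item $P$ is balanced.
\item For some variables $w_1,\dots,w_k$ of positive weights, $\Sym_R(P)[w_1,\dots,w_k]$ contains $n+k$ homogeneous elements whose common zero set is the zero section.
\end{enumerate}
\end{theorem}

To prove it, we start with too many homogeneous equations and lower the excess one step at a time. The obstruction at each step is a local orientation in the sense of \cite{M3}, and it has a class in motivic stable cohomotopy. This class vanishes after a thickening, by Morel's computation of the rational sphere spectrum. The main work is to turn that vanishing into equations while keeping control of their leading forms.

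Several ideas come from earlier work. Passing to a thickening with free conormal bundle is Ferrand's strategy. Lemma \ref{sub} is modeled on the subtraction principle for Euler class groups \cite{BS}, Theorem \ref{compare} on affine representability \cite{AHW}, and Theorem \ref{lift} on the homotopy theorem of Mandal \cite{M2}, which was suggested by Nori. We use two devices of Quillen: the projection argument from his proof of Gersten's conjecture \cite{Q1}, and his patching argument \cite{Q2}. The local input is the theory of framed correspondences of Voevodsky and Garkusha--Panin \cite{GP, E1}.

In \S\ref{s2} we develop the algebra of local orientations with finite support. In \S\ref{s3} we show that their naive homotopy classes compute stable cohomotopy. In \S\ref{s4} we lift homotopies to systems of equations with nondegenerate leading forms. In \S\ref{s5} we prove Theorem \ref{sop}, and in \S\ref{cons} we deduce the other results.

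\section{Local orientations and monic systems}\label{s2}

\begin{notations}
All rings are noetherian $\Q$-algebras. A ring is \emph{basic} if it has the form $\Q[z_1,\dots,z_m]_s$. The letter $B$ denotes a base ring, $P$ a projective $B$-module of rank $n$, and $A=\Sym_B(P)$. Adjoining $k$ variables to $A$ replaces $P$ by $P\oplus B^k$. Objects ``over $B'$'' live on $A\otimes_BB'$.

A \emph{system} is a vector $f\in A^r$, and its \emph{excess} is $r-n$. Its zero scheme is $V(f)$. The standard basis of $A^r$ is $\e_1,\dots,\e_r$, and $E_r$ is the elementary group.

Put $A_{\leq b}=\bigoplus_{i\leq b}\Sym^i(P)$. An ideal $J$ is \emph{$b$-bounded} if $A=A_{\leq b}+J$. If $A/J$ is finite over $B$, this holds for some $b$. We will need a uniform version:
\begin{equation}\label{bound}
\parbox{0.85\textwidth}{If $A/J$ is finite over $B$, with fibres of vector space dimension $\leq\ell$, and $\mu(J/J^2)\leq r$, then $J^2$ is $(r+1)\ell$-bounded.}
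\end{equation}
Indeed, the fibres of $A/J^2$ have dimension $\leq(r+1)\ell$. In each fibre the images of the $A_{\leq i}$ increase strictly until they fill it. Now apply Nakayama's lemma.
\end{notations}

\begin{definition}
A \emph{pair} $\xi=(f,D)$ consists of a system $f$ and an open and closed subscheme $D\subset V(f)$ that is finite over $B$. Unless stated otherwise, \emph{the excess is positive}. Let $I=I(\xi)$ be the ideal of $D$. Then $I=(f)+I^2$, so $f$ is a local orientation of $I$. The pair is \emph{empty} if $D$ is. We write $[f]=(f,V(f))$ when $V(f)$ is finite over $B$.

If $f'\equiv f \bmod I^2$, then $(f',D)$ is a pair with the same ideal, by Nakayama's lemma. We call it \emph{congruent} to $\xi$, and write $(f',D)\equiv\xi$. If moreover $V(f')$ is finite, we say that $\xi$ is a \emph{part} of $[f']$, with \emph{residual} $(f',V(f')\setminus D)$.

The \emph{suspension} of $\xi$ is the pair $\Sigma\xi=((f,w),D\times 0)$ on $A[w]$. For $\epsilon\in GL_r(A)$, put $\epsilon\xi=(\epsilon f,D)$.
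\end{definition}

\begin{lemma}\label{E}
Suppose $r\geq2$ and $(f',D)\equiv(f,D)$, with ideal $I$. For every $L$ there is $\epsilon\in E_r(A)$ with $f'\equiv\epsilon f \bmod I^L$.
\end{lemma}

\begin{proof}
Work modulo $I^L$, so that $I=(f)$. Suppose $f'\equiv f \bmod I^k$ with $k\geq 2$. The difference is a sum of vectors $cf_af_b\e_i$ with $c\in I^{k-2}$. If $a\neq i$ or $b\neq i$, adding such a vector is an elementary operation. If $a=b=i$, choose $l\neq i$. The matrix $1+cf_i(\e_i+\e_l)(\e_i-\e_l)^t$ lies in $E_r$, and it adds $cf_i^2\e_i$ together with vectors of the first kind. All these matrices are $\equiv1 \bmod I^{k-1}$, so their effects add up modulo $I^{k+1}$. Conclude by induction on $k$.
\end{proof}

For the rest of this section, $A=B[v_1,\dots,v_n]$.

\begin{definition}
A system $G$ is \emph{monic} if, for some positive weights on the $v_i$, it has $n$ distinct entries $G_{(1)},\dots,G_{(n)}$ such that the leading form of $G_{(i)}$ is $\pm v_i^{d_i}$, with $d_i\geq1$. The other entries are \emph{spare}. Then $A/(G)$ is generated by $\prod d_i$ elements over $B$. The system is \emph{$b$-monic} if, in addition, each $v_i^{d_i}$ has larger weighted degree than all elements of $A_{\leq b}$.

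A pair is \emph{null} if some iterated suspension of it is congruent to $[G]$ with $G$ monic. A pair $\xi$ \emph{bounds} if there is a pair $\eta$ on $A[w]$, with the same number of entries (so possibly of excess zero), such that $\eta|_{w=0}\equiv\xi$.
\end{definition}

\begin{lemma}\label{raise}
Let $G$ be monic with a spare entry $G_q$. For every $b$ there is a $b$-monic $G'$ with $[G']\equiv[G]$ and $G'_q-1\in(G_q-1)$.
\end{lemma}

\begin{proof}
For large $K$, put $c=\prod_i(1+v_i^KG_{(i)})$ and $e=1-(1-c)^2$. Define
\[
G'_{(i)}=G_{(i)}(1+v_i^KG_{(i)}),\qquad G'_q=1+e(G_q-1),
\]
and keep the other entries. Then $G'\equiv G \bmod (G)^2$. At a zero of $G'$ we have $e\neq0$, hence $c\ne0$. So all $G_{(i)}$ vanish there, and then so does $G_q$.
\end{proof}

\begin{lemma}\label{part}
Let $\xi$ be a pair and $\mathfrak a\subset B$ an ideal. Suppose $\xi \bmod \mathfrak a$ is a part of $[\bar G]$, with $\bar G$ monic over $B/\mathfrak a$. Then $\xi$ is a part of $[G]$ for a monic $G$ whose reduction modulo $\mathfrak a$ gives a pair congruent to $[\bar G]$. In particular, taking $\mathfrak a=B$, every pair is a part of $[G]$ for some monic $G$.
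\end{lemma}

\begin{proof}
Write $\xi=(f,D)$, and choose $b$ so that $I^2$ is $b$-bounded. By Lemma \ref{raise} we may assume that $\bar G$ is $b$-monic. Lift it to a $b$-monic $G^0$. The entries of $f-G^0$ lie in $I^2+\mathfrak aA=I^2+\mathfrak aA_{\leq b}$. So $f\equiv G^0+\delta \bmod I^2$ with $\delta\in\mathfrak aA_{\leq b}^r$. Take $G=G^0+\delta$.
\end{proof}

\begin{lemma}\label{sub}
\begin{enumerate}
\item Let $G$ be monic, and let $\xi$ be a part of $[G]$ with residual $\xi'$. If $\xi'$ is null, so is $\xi$, and conversely.
\item A pair is null if and only if some iterated suspension of it bounds. In particular, $GL_r(A)$ preserves null pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_q$ be a spare entry of a monic system $G$. Then $[G]$ bounds, by $[G-w\e_q]$. So a null pair has a suspension that bounds. It remains to prove, in the situation of (1), that \emph{if $\xi'$ bounds, then $\xi$ is null}. This gives (1). Applied twice, with Lemma \ref{part}, it gives the rest of (2).

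Let $\eta=(H,Y)$ restrict to $\xi'$ at $w=0$. Put $J=I(\eta)$ and $I=I(\xi)$. The ideals $J$ and $(I,w)$ of $A[w]$ are comaximal. Choose $b$ so that $J^2\cap(I,w)$ is $b$-bounded, and assume that $G$ is $b$-monic.

Setting $w=0$ maps $J^2$ onto $I(\xi')^2$. Hence $H\equiv G+wa \bmod J^2$ for some $a\in A[w]^r$, and we may take $a\equiv0 \bmod (I,w)$. Changing $a$ modulo $J^2\cap(I,w)$, we arrange that $a\in w^K\e_q+A[w]_{\leq b}^r$, with $K$ as large as we like. Give $w$ a small weight, and then take $K$ large. The system $G+wa$ has entries with leading forms $\pm v_i^{d_i}$ and $w^{K+1}$, and $\eta$ is a part of $[G+wa]$.

Let $J'$ be the ideal of the residual, so that $J'+(w)=(I,w)$. Choose $e\in J'^2$ with $e\equiv1 \bmod J$. The system
\[
G^*=\bigl(G+wa,\ w+e(1-w)\bigr)
\]
is monic. Its last entry is $1$ on $Y$ and is $w$ on $V(J')$. So its zero set is $V(I,w)$. Also $G^*\equiv(G,w) \bmod (I,w)^2$. Therefore $[G^*]\equiv\Sigma\xi$.
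\end{proof}

\begin{lemma}\label{poly}
Let $B$ be basic. A pair over $B[\tau_1,\dots,\tau_k]$ is null if its restriction to the origin $\tau=0$ is null.
\end{lemma}

\begin{proof}
By Lemmas \ref{part} and \ref{sub}, we may assume that $\xi=(f,D)$ is empty over the origin. As $D$ is finite, $I$ contains some $\rho\in B[\tau]$ with $\rho(0)=1$. Write $B=\Q[z]_s$ and $C=\Q[z,\tau]$. After an automorphism $\tau_i\mapsto s^N\tau_i$ of $B[\tau]$, we have $\rho\in1+sC$. Then $C/\rho^2=C_s/\rho^2$. So, up to congruence, $\xi$ comes from a pair over $C$, and we replace $B[\tau]$ by $C$.

After a linear change of variables, $C=C'[t]$ and a scalar multiple of $\rho$ is monic in $t$. Thus $D$ is finite over $C'$. Substitute $t+w$ for $t$ in $\xi$. The resulting subscheme is isomorphic to $D\times_{C'}\Spec C$, which is finite over $C$. So $\xi$ bounds.
\end{proof}

\begin{lemma}\label{normal}
Suppose every pair over $B[\tau]$ that is empty over $\tau=0$ is null. Then every such pair has an iterated suspension congruent to $[\epsilon G]$, where $\epsilon$ is in the elementary group, and $G$ is monic with a spare entry $\equiv1 \bmod \tau$.
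\end{lemma}

\begin{proof}
Let $(f,D)$ be the pair, with ideal $I$. As $\tau$ is invertible on $D$, the system $(\tau f_1,f_2,\dots,f_r)$ also forms a pair with $D$. After suspension this pair is congruent to $[F]$, with $F$ monic. Write $F=F^0+\tau H$ with $F^0=F|_{\tau=0}$; then $V(F^0)=\emptyset$. Let $F_q$ be spare. Adjoin a variable $w$, put $t=w+\tau$, and consider
\[
F^*=F^0+tH+t^Kw\,\e_q=F+w(H+t^K\e_q).
\]
For a small weight on $w$ and large $K$, it has entries with leading forms $\pm v_i^{d_i}$ and $w^{K+1}$. Since $V(F^0)=\emptyset$, there is $u$ with $ut\equiv1 \bmod (F^*)^2$. Put $G=(F^*,1-\tau u)$. This system is monic, and its last entry is spare.

We have $1-\tau u\equiv uw \bmod (F^*)^2$, so $(G)=(I,w)$. Modulo $(I,w)^2$, the system $G$ is obtained from $(f,w)$ by a triangular matrix over $A/I$ with diagonal $(\tau,1,\dots,1,\tau^{-1})$. By Whitehead's lemma this matrix lies in $E_{r+1}(A/I)$. So it lifts to $E_{r+1}(A[w])$.
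\end{proof}

\begin{proposition}\label{horn}
Let $B$ be basic, and $\Lambda_k=B[\tau_1,\dots,\tau_k]/(\tau_1\cdots\tau_k)$. Every pair over $\Lambda_k$ has an iterated suspension that extends to $B[\tau_1,\dots,\tau_k]$.
\end{proposition}

\begin{proof}
We first show that \emph{a pair $\xi$ over $\Lambda_k$ is null if it is null at the origin}. We use induction on $k$, for all basic $B$. The case $k=1$ is trivial.

Let $k>1$ and $\tau=\tau_k$. Then $\Spec\Lambda_k$ is the union of the affine space $\{\tau=0\}$ and $\Spec\Lambda_{k-1}[\tau]$. On the first, $\xi$ is null by Lemma \ref{poly}. By Lemmas \ref{part} and \ref{sub}, we may assume that $\xi$ is empty there.

Any pair over $\Lambda_{k-1}[\tau]$ that is empty over $\tau=0$ is null, by Lemma \ref{poly} and the induction hypothesis for $B[\tau]$. So Lemma \ref{normal} applies to the restriction of $\xi$ to $\Lambda_{k-1}[\tau]$, and gives $\epsilon$ and $G$. Lift $\epsilon$ to the elementary group over $\Lambda_k$. Lift $G$ to a monic system over $\Lambda_k$, keeping the spare entry $\equiv1 \bmod\tau$. Both $[\epsilon G]$ and the suspension of $\xi$ lie over the open set $\tau\neq0$, where the two base rings agree. Hence they are congruent, and $\xi$ is null.

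Now let $\xi$ be arbitrary. Its restriction $\xi_0$ to the origin is a part of $[G]$ for a monic $G$ over $B$. Let $\xi_0'=(G,D')$ be the residual. Let $\eta$ be the pair $((G,w-1),D'\times1)$, viewed over $B[\tau_1,\dots,\tau_k]$. By the Chinese remainder theorem, the disjoint union of $\Sigma\xi$ and $\eta$ is a pair $\theta$ over $\Lambda_k$, well defined up to congruence.

At the origin, $\theta\equiv[(G,w-e)]$, where $e\in I(\xi_0)^2$ and $e\equiv1 \bmod I(\xi_0')^2$. This system is monic for a large weight on $w$. So $\theta$ is null, and after suspension $\theta\equiv[\bar G]$ with $\bar G$ monic. Apply Lemma \ref{part} to $\eta$, $\bar G$ and $\mathfrak a=(\tau_1\cdots\tau_k)$. The residual of $\eta$ extends a suspension of $\xi$, up to congruence. Changing its system modulo the square of its ideal makes it an exact extension.
\end{proof}

\section{The obstruction class}\label{s3}

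From now on, $R$ is as in Theorem \ref{sop}, $P$ is a projective $R$-module of rank $n$, and $\V=\Spec\Sym_R(P)$. An $R$-algebra $B$ is \emph{good} if it is basic and $P\otimes B$ is free. Finitely many good principal open sets cover $\Spec R$.

Fix $r>n$. For an $R$-algebra $B$, let $\cP(B)$ be the set of pairs over $B$ of excess $r-n$, in the colimit over suspensions. Let $\Delta^\bullet$ be the algebraic simplices and $T^r=\A^r/(\A^r\setminus0)$. For smooth $B$, put
\[
X(B)=\cP(B[\Delta^\bullet]),\qquad \cY(B)=\operatorname{Map}_{SH(\Q)}\bigl(\Sigma^\infty\Th(\V_B),\,\Sigma^\infty T^r\bigr).
\]
The pre-sheaf of spaces $\cY$ is $\A^1$-invariant and satisfies Zariski descent.

A pair $(f,D)$ involving $k$ extra variables defines a morphism of pointed Nisnevich sheaves
\[
\PP(\V_B\oplus1)/\PP(\V_B)\wedge(\PP^1,\infty)^{\wedge k}\longrightarrow T^{r+k}.
\]
It is given by $f$ near $D$, and by the base point away from $D$. This construction is compatible with suspension, and gives a map $X\to\cY$. We call the image $\zeta(\xi)\in\pi_0\cY(R)$ of a pair $\xi$ its \emph{obstruction class}. Empty pairs have class zero.

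\begin{theorem}\label{compare}
The map $X(R)\to\cY(R)$ is a weak equivalence. In particular, if $\zeta(\xi)=0$, then an iterated suspension of $\xi$ is joined to an empty pair by a finite chain of pairs over $R[\tau]$.
\end{theorem}

We deduce this from a known local statement. Recall from \cite[\S2]{GP} that a framed correspondence of level $k$ from $U$ to $T^j$ consists of a closed subset $D\subset\A^k_U$, finite over $U$, and $k+j$ functions on the henselization along $D$ whose zero set is $D$. The colimit over suspensions is $\Fr(U,T^j)$.

\begin{theorem}[{\cite[Theorem 4.1]{GP}, \cite[Theorem 3.4.11]{E1}; see also \cite[\S3]{E2}}]\label{GP}
Let $j\geq1$, and let $\mathcal O$ be a local ring of a smooth $\Q$-scheme. The canonical map
\[
\Fr(\Delta^\bullet_{\mathcal O},T^j)\longrightarrow(\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}T^j)(\mathcal O)
\]
is a group completion, for the addition given by disjoint union.
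\end{theorem}

The first reference proves this locally for the Nisnevich topology. The second compares the Zariski and Nisnevich sheafifications of homotopy invariant framed pre-sheaves.

\begin{lemma}\label{stalk}
The map $X\to\cY$ is a weak equivalence at each local ring of $R$.
\end{lemma}

\begin{proof}
Put $j=r-n$, and suppose first that $n=0$. On affine schemes, both $\cP$ and $\Fr(-,T^j)$ map onto the pre-sheaf of congruence classes. Two elements in the same class are joined by the straight line between their systems. So the \v Cech nerve of each surjection is homotopically constant after evaluation on $\Delta^\bullet$. Hence $X\to\Fr(\Delta^\bullet\times-,T^j)$ is a weak equivalence on affine schemes.

A monic $[G]$ is homotopic to an empty pair: move a spare entry linearly to $1$. So $\pi_0X$ is a group, by Lemma \ref{part}. Now Theorem \ref{GP} applies.

For general $n$, choose a basis $v_1,\dots,v_n$ of $P$ over the local ring. Adjoining the $v_i$, both as variables and as equations, maps the space $X$ for rank $0$ to the space $X$ for rank $n$. On $\cY$, the corresponding map is the equivalence given by smashing with $T^n$. At each even level, the map on $X$ is an $n$-fold suspension followed by even permutations of the variables and of the equations, for a suitable placement of the new equations. Even permutations are products of elementary matrices, so they are homotopic to the identity. Thus this map is also a weak equivalence.
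\end{proof}

\begin{lemma}\label{dilate}
Let $C$ be a domain and $0\neq t\in C$. Let $\xi=(f,D)$ be a pair over $C_t[\tau]$ such that $\xi(0)$ comes from a pair $\xi_0=(f_0,D_0)$ over $C$. For large $N$, the pair $\xi(t^N\tau)$ extends to a pair over $C[\tau]$ that equals $\xi_0$ modulo $t$ and modulo $\tau$.
\end{lemma}

\begin{proof}
For large $N$, the system $f(t^N\tau)$ is defined over $C[\tau]$ and is $\equiv f_0 \bmod t$. Let $\tilde D$ be the subset of its zero set given by $D(t^N\tau)$ over $t\neq0$ and by $D_0\times\A^1$ over $t=0$.

Choose a function $e$ equal to $1$ on the scheme $D$ and to $0$ on the rest of $V(f)$. Choose $e_0$ likewise for $\xi_0$. Changing $e$ modulo $(f)$, we arrange that $e(0)=e_0$. For large $N$, the function $e(t^N\tau)$ is defined over $C[\tau]$ and is $\equiv e_0\bmod t$. It shows that $\tilde D$ is open and closed in the zero set.

Let $p$ be one of finitely many algebra generators of $A$, and let $m_0$ be a nonconstant monic polynomial over $C$ with $m_0(p)=0$ on $D_0$. On $D$ we have $m_0(p)=\tau y$, with $y$ integral over $C_t[\tau]$. So $p$ satisfies on $D$ a monic equation that is congruent modulo $\tau$ to a power of $m_0$. After the substitution, this equation is defined over $C[\tau]$ and holds at all points of $\tilde D$. Hence $\tilde D$ is finite.
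\end{proof}

\begin{proposition}\label{MV}
Let $B$ be a principal localization of $R$, and let $s,t\in B$ be comaximal, with $B_{st}$ good. Then $X(B)$ is the homotopy pullback of $X(B_s)\to X(B_{st})\leftarrow X(B_t)$.
\end{proposition}

\begin{proof}
Write $X'=X(B_{st})$. A horn in $\Delta^k$ is the union of the coordinate hyperplanes of $\A^k$. Compatible pairs on these hyperplanes glue to a pair over $\Lambda_k$. So $X'$ is a Kan complex, by Proposition \ref{horn}.

For a simplicial set $\Pi$ over $X'\times X'$, put $\cH(\Pi)=X(B_s)\times_{X'}\Pi\times_{X'}X(B_t)$. Let $\Pi_1=X(B_{st}[\tau])$, mapped to $X'\times X'$ by $\tau=0,1$. We claim that the inclusion $X(B)\to\cH(\Pi_1)$ by constant paths is a weak equivalence.

Let $K$ be a finite simplicial subset of $\cH(\Pi_1)$. Choose $\phi\in B$ with $\phi\equiv0 \bmod t^N$ and $\phi\equiv1 \bmod s^N$, for large $N$. Deform each path $\xi(\tau)$ of $K$ by
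\[
\xi\bigl((1-\lambda)\tau+\lambda\phi\bigr).
\]
By Lemma \ref{dilate}, its end at $\tau=0$ extends over $B_s[\lambda]$, and its end at $\tau=1$ extends over $B_t[\lambda]$. These extensions are canonical, so they respect faces and degeneracies. At $\lambda=1$ the path is constant, and its two ends glue to a pair over $B$. The deformation is constant on $K\cap X(B)$. This proves the claim.

It remains to compare $\Pi_1$ with a path object. Let $\Pi_0$ be the twisted arrow construction of $X'$, whose $p$-simplices are $X'_{2p+1}$. Reversal of coordinates identifies $X'$ with its opposite. As $X'$ is Kan, the map $\Pi_0\to X'\times X'$ is a Kan fibration and both projections are weak equivalences \cite[\S5.2.1]{HA}. Identify $\Delta^{2p+1}$ with the join of two copies of $\Delta^p$. The fold map to $\Delta^p$, and the map $\Delta^p\times\A^1\to\Delta^{2p+1}$ given by $(x,\tau)\mapsto((1-\tau)x,\tau x)$, induce weak equivalences $X'\to\Pi_0\to\Pi_1$ over $X'\times X'$. So $\cH(\Pi_0)$ is the homotopy pullback.

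Factor $\Pi_1\to X'\times X'$ as a weak equivalence $\Pi_1\to\Pi_2$ followed by a fibration. In the sequence
\[
X(B)\to\cH(\Pi_0)\to\cH(\Pi_1)\to\cH(\Pi_2),
\]
both composites of two consecutive maps are weak equivalences. Hence all three maps are.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Let $B$ be a good principal localization of $R$. On the principal open subsets of $\Spec B$, the pre-sheaf $X$ satisfies excision for all two-element covers, by Proposition \ref{MV}. So it satisfies Zariski descent there \cite[\S\S2--3]{AHW}. On a noetherian space of finite dimension, equivalences of sheaves of spaces are detected on stalks \cite[\S7.2.4]{HTT}. By Lemma \ref{stalk}, $X(B)\simeq\cY(B)$.

In general, write $1=s_1+\dots+s_k$ in $B$, with each $B_{s_i}$ good, and use induction on $k$. Apply Proposition \ref{MV} to $s_k$ and $1-s_k$, noting that $\Spec B_{1-s_k}$ is covered by $k-1$ good principal open sets.
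\end{proof}

\section{Homotopy and the lifting property}\label{s4}

Now let $P\neq0$ be weighted. Variables that we adjoin receive positive rational weights of our choice.

\begin{definition}
A system $F$ is \emph{proper}, with \emph{degrees} $d_i>0$, if $F_i$ has weighted degree $\leq d_i$, and the components of degree $d_i$ have no common zero outside the zero section. Then $V(F)$ is finite over the base.

A \emph{thickening} is a vector $\Psi\in A[w_1,\dots,w_k,y_1,\dots,y_r]^{r+k}$, with $k\geq0$, whose zero set is $\{w=y=0\}$. It acts on pairs by $\Psi(f,D)=(\Psi(w,f),D\times0)$, and preserves the excess. Write $\xi'\succ\xi$ if $\xi'\equiv\Psi\xi$ for some $\Psi$. We say that $\xi$ has the \emph{lifting property} if $[F]\succ\xi$ for some proper system $F$.
\end{definition}

The relation $\succ$ is transitive. Indeed, let $\xi'=(f',D')\equiv\Psi(f,D)$ and $\xi''\equiv\Psi'\xi'$. By Lemma \ref{E}, we have $f'\equiv\epsilon\Psi(w,f)$ modulo a power of $I(\xi')$ contained in $I(\xi'')^2$. So $\xi''\equiv(\Psi'\circ\epsilon\Psi)(f,D)$. Consequently, if $\xi'\succ\xi$ and $\xi'$ has the lifting property, so does $\xi$. The lifting property is preserved by base change.

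\begin{theorem}\label{lift}
Let $\xi$ be a pair over $R[\tau]$. If $\xi(0)$ has the lifting property, so does $\xi(1)$.
\end{theorem}

To modify a proper system, we need its degrees to be large compared with the bound of the ideal along which we modify it. Raising each equation to a power increases both. The following thickening increases only the degrees.

Given $\gamma\in w\Q[w]^r$ and $N\geq1$, put $y_i'=y_i+\gamma_i(w)$ and
\[
\Phi_N(w,y)=\bigl(y_1'-w^N,\ y_2'-(y_1')^N,\ \dots,\ y_r'-(y_{r-1}')^N,\ (y_r')^N\bigr).
\]
Set $M=N^{r+1}$ and $\gamma^{(N)}=\gamma-(w^N,w^{N^2},\dots,w^{N^r})$. Then
\begin{equation}\label{beta}
\Phi_N=\beta\cdot\bigl(y+\gamma^{(N)},\,w^M\bigr)
\end{equation}
for a lower unitriangular matrix $\beta$ over $\Q[w,y]$. In particular, $\Phi_N$ is a thickening.

Let $F$ be proper, with degrees $d_i$ and top components $h_i$. Fix a weight on $w$ so small that $\deg\gamma_i<d_i$. For large $N$, the system $\Phi_N(w,F)$ is proper, with top components $-w^N,-h_1^N,\dots,-h_{r-1}^N,h_r^N$. \emph{All its degrees tend to infinity with $N$.}

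\begin{lemma}\label{room}
For every pair $\xi=(f,D)$ there are $\gamma$ and $b$ such that $I(\Phi_N\xi)^2$ is $b$-bounded for all large $N$.
\end{lemma}

\begin{proof}
Let the entries of $f$ lie in $A_{\leq\delta}$. Since $r>n$, there is $\Delta$ with $\binom{\Delta+r}{r}>\binom{\Delta\delta+n}{n}$. So, for each residue field $\kappa$ of the base, some nonzero $Q\in\kappa[y]$ of degree $\leq\Delta$ satisfies $Q(f)=0$ in $A\otimes\kappa$.

Put $\gamma_i=w^{(\Delta+1)^i}$. Distinct monomials of $Q$ give distinct powers of $w$. Hence $Q(-\gamma)$ is nonzero, and its degree is at most $\ell=\Delta(\Delta+1)^r$.

Let $N>\ell$ and $I_N=I(\Phi_N\xi)$. In $(A[w]/I_N)\otimes\kappa$, the element $w$ is nilpotent, and $Q(-\gamma^{(N)})=0$ by (\ref{beta}). Also $Q(-\gamma^{(N)})\equiv Q(-\gamma)\bmod w^N$. So $w^\ell=0$ in this ring. Since $A[w]/(I_N,w)=A/I(\xi)$, the fibres of $A[w]/I_N$ have dimension bounded independently of $N$. Apply (\ref{bound}).
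\end{proof}

\begin{proposition}\label{remove}
Let $B$ be a polynomial ring over $R$, and let $s\in B$ with $B_s$ good. Let $F$ be proper over $B[\tau]$, and let $\xi$ be a part of $[F]$ whose residual is empty over $\tau=0$. Then $\xi(s^m\tau)$ has the lifting property for some $m$.
\end{proposition}

\begin{proof}
We may write $\xi=(F,W)$, with residual $\xi'=(F,D)$. In Steps 1--3 we work over $B_s[\tau]$, and $A$ denotes the polynomial ring obtained from a basis of $P\otimes B_s$.

\smallskip\noindent\emph{Step 1: choice of constants.}
We may suspend $F$. By Lemmas \ref{poly} and \ref{normal}, we then have $\xi'\equiv[\epsilon G]$, with $G$ monic and with a spare entry $G_q\equiv1\bmod\tau$. Take $\gamma$ and $b$ from Lemma \ref{room} for $\xi'$. By Lemma \ref{raise}, assume that $G$ is $b$-monic.

Choose $K$ so large that, for every $c\in A[w]_{\leq b}^r$, the system
\[
H_c=G+wc-w^K\e_q
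\]
has entries with leading forms $\pm v_i^{d_i}$ and $-w^K$. Here we use the weights that make $G$ monic, and a small weight on $w$. Then $A[w]/(H_c)$ is generated by $\ell=K\prod d_i$ elements. Put $b'=(r+2)\ell$. These auxiliary weights play no further role.

Adjoin a variable $u$ of weight $1$. Choose a large multiple $N$ of $K$ such that $F^*=\Phi_N(w,F)$ is proper, and its degrees exceed the weighted degree of every element of $A[w,u]_{\leq b'+1}$. Put $I_N=I(\Phi_N\xi')$, so that $I_N^2$ is $b$-bounded.

\smallskip\noindent\emph{Step 2: the thickened residual bounds, with a bound independent of $N$.}
By Lemma \ref{E}, we can change $\epsilon$ so that $F\equiv\epsilon G\bmod I_N^2$. As $\tau$ is invertible modulo $I_N^2$, there is $c\in\tau A[w]^r_{\leq b}$ with
\[
c\equiv\epsilon^{-1}(\gamma^{(N)}/w)+w^{K-1}\e_q\pmod{I_N^2}.
\]
Then $H=H_c$ satisfies $\epsilon H\equiv F+\gamma^{(N)}\bmod I_N^2$. With $\beta$ as in (\ref{beta}), put
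\[
H^*=\beta(w,F)\cdot(\epsilon H,\ w^M-u),\qquad J=(H^*)\subset A[w,u].
\]
We have $A[w,u]/J=A[w]/(H)$. So $J^2$ is $b'$-bounded, by (\ref{bound}). The system $H^*|_{u=0}$ is $\equiv F^*\bmod I_N^2$, and its zero set is $D\times0$. Hence it generates $I_N$.

Modulo $\tau$ we have $H_q=1-w^K$. Since $K$ divides $M$, it follows that
\begin{equation}\label{uone}
u\equiv1\bmod(J,\tau).
\end{equation}

\smallskip\noindent\emph{Step 3: removal of the residual.}
Setting $u=0$ maps $J^2$ onto $I_N^2$. Therefore $H^*\equiv F^*+ua\bmod J^2$ for some $a\in A[w,u]_{\leq b'}^{r+1}$. By the choice of $N$, the system $F^*+ua$ has the same top components as $F^*$. Its zero scheme is a disjoint union $V(J)\sqcup V(J')$, and $V(J',u)$ has support $W\times0$.

Choose $e\in J'^2$ with $e\equiv1\bmod J$. By (\ref{uone}), for every $L$ there is $\theta\in A[w,u]_{\leq b'}$ with $1-u^L\equiv\tau\theta\bmod J$. Take $L$ larger than the weighted degree of every element of $eA[w,u]_{\leq b'}$. Then
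\[
\tilde F=(F^*+ua,\ u^L+\tau e\theta)
\]
is proper. Its last entry is $1$ on $V(J)$ and is $u^L$ on $V(J')$. So its zero set is $W\times0$.

Let $\Psi$ be the thickening $(\Phi_N(w,y)+ua,\ u^L)$. Then $J'\subset I(\Psi\xi)$, and hence $\eta=e\theta$ lies in $I(\Psi\xi)^2$. Thus $[\tilde F]\equiv\Psi\xi$ over $B_s[\tau]$.

\smallskip\noindent\emph{Step 4: clearing denominators.}
Substitute $s^{k}u$ for $u$, and divide the last entries of $\tilde F$ and $\Psi$ by $s^{kL}$. For large $k$, the term $ua$ is now defined over $B[\tau]$, and so is $\Psi$. The last entry of $\tilde F$ still has the form $u^L+\tau\eta$, with $\deg\eta<L$.

Let $\mathcal I$ be the ideal of $\Psi\xi$ over $B[\tau]$. Choose $m\geq1$ with $s^{m-1}\eta\in\mathcal I^2$, and substitute $s^m\tau$ for $\tau$ everywhere. Then $\tilde F$ is a proper system over $B[\tau]$, and it differs from $\Psi(w,u,F)$ by an element of $s\mathcal I^2$.

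Over $s\neq0$, the zero set of $\tilde F$ is the support of $(\Psi\xi)(s^m\tau)$, by Step 3. Over $s=0$, it is $V(F|_{\tau=0})\times0$. This is again that support, because $D$ is empty over $\tau=0$. Hence $[\tilde F]\succ\xi(s^m\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
Let $B$ and $s$ be as in Proposition \ref{remove}. We claim that \emph{if $\xi$ is a pair over $B[\tau]$ and $\xi(0)$ has the lifting property, then so does $\xi(s^m\tau)$ for some $m$.}

Let $[F_0]\equiv\Psi\xi(0)$ with $F_0$ proper. Replace $\xi$ by $\Psi\xi$, and then by a congruent pair $(f,W)$, so that $\xi(0)=[F_0]$. Take $\gamma$ and $b$ from Lemma \ref{room} for $\xi$. For large $N$, we can write
\[
\Phi_N(w,f)\equiv\Phi_N(w,F_0)+\tau\delta\pmod{I(\Phi_N\xi)^2},\qquad\delta\in A[w]_{\leq b}^{r+1},
\]
and the right-hand side is a proper system $F$. The pair $\Phi_N\xi$ is a part of $[F]$, and its residual is empty over $\tau=0$. So the claim follows from Proposition \ref{remove}.

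Now let $s_1,\dots,s_k$ generate the unit ideal of $R$, with each $R_{s_i}$ good. Apply the claim successively to $B=R[\tau_1,\dots,\tau_{i-1}]$ and $s=s_i$. We obtain exponents $m_i$ such that $\xi(s_1^{m_1}\tau_1+\dots+s_k^{m_k}\tau_k)$ has the lifting property. Specialize the $\tau_i$ to elements of $R$ for which this sum is $1$.
\end{proof}

\begin{corollary}\label{nozero}
Let $F$ be a proper system over $R$, of positive excess, with $\zeta([F])=0$. After adjoining variables, there is a proper system of the same excess that has no zeros.
\end{corollary}

\begin{proof}
The suspensions of $F$ are proper. By Theorems \ref{compare} and \ref{lift}, an empty pair of the same excess has the lifting property.
\end{proof}

\section{Homogeneous systems of parameters}\label{s5}

Let $h=(h_1,\dots,h_r)$ be homogeneous elements of $\Sym_R(P)$, of positive degrees $d_i$, whose zero set is the zero section $S\cong\Spec R$. Rescale so that all weights and degrees are integers. Then $\mathbb G_m$ acts on $\V$, and $h$ is an equivariant map to the representation $\A^r$ with weights $d_i$.

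We use equivariant Chow groups \cite{EG}, for which $CH^*_{\mathbb G_m}(S)=CH^*(S)[t]$. The pullback by $h$ of the class of the origin is supported on $S$. So it is given by a class $\alpha\in CH^{r-n}_{\mathbb G_m}(S)$. Forgetting the support and restricting to $S$ gives
\begin{equation}\label{euler}
\alpha\cdot\prod_\lambda\prod_x(\lambda t-x)=d_1\cdots d_r\,t^r,
\end{equation}
where $x$ runs over the Chern roots of $P_\lambda$. The double product is a scalar multiple of $t^n$, with rational coefficients, exactly when the power sums of the $x/\lambda$ vanish. That is the condition that $P$ be balanced.

\begin{lemma}\label{vanish}
If $P$ is balanced and $r>n$, then $\zeta([(h,w^{2m})])=0$ for some $m\geq1$.
\end{lemma}

\begin{proof}
By (\ref{euler}), $\alpha$ is rationally a scalar multiple of $t^{r-n}$. Setting $t=0$, we see that the image of $\zeta([h])$ in
\[
H^{2r,r}(\Th(\V),\Q)=CH^{r-n}(S)\otimes\Q
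\]
is zero.

We now use Morel's theorem \cite[Theorems 16.1.4 and 16.2.13]{CD}. It says that the idempotent $(1+\langle-1\rangle)/2$ splits off the rational motivic cohomology spectrum from the rational sphere spectrum. As $\Sigma^\infty\Th(\V)$ is compact, we get $m(1+\langle-1\rangle)\zeta([h])=0$ for some $m\geq1$. The pair $[(h,w^{2m})]$ represents the smash product of $[h]$ with the map $w\mapsto w^{2m}$. That map has degree $m(1+\langle-1\rangle)$ in $GW(\Q)$ \cite{Mo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sop}]
We may assume $P\neq0$. Adjoining variables does not affect whether $P$ is balanced. If (2) holds, apply (\ref{euler}) with excess zero. Then $\alpha$ is an integer, so $P$ is balanced.

Conversely, let $P$ be balanced. Generators of the modules $P_\lambda$ form a homogeneous system whose zero set is the zero section. Suppose that, after adjoining variables, we have such a system of excess $j\geq1$. By Lemma \ref{vanish} and Corollary \ref{nozero}, after adjoining more variables, there is a proper system $F$ of excess $j$ without zeros.

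Adjoin one more variable $x$, whose weight divides all the weights and all the degrees of $F$. Homogenize each entry of $F$ to its degree, using $x$. On $x=0$, the new system vanishes only on the zero section, because $F$ is proper. A geometric zero with $x\neq0$ could be rescaled to $x=1$, and would give a zero of $F$. So we have a homogeneous system of excess $j-1$ whose zero set is the zero section. After $j$ such steps we obtain (2).
\end{proof}

\subsection{The consequences}\label{cons}

Let $R_d$ be the coordinate ring over $\Q$ of the variety of idempotent $2d\times2d$ matrices of rank $d$. This variety is an affine space bundle over a Grassmannian, and it is covered by affine spaces of dimension $m=2d^2$. Let $E$ and $E'$ be the image and the kernel of the universal idempotent, so that $E\oplus E'=R_d^{2d}$.

\begin{theorem}\label{universal}
There is $c(d)\geq d+2$ with the following property. For every $c\geq c(d)$, the augmentation ideal $\mathfrak n$ of $\Sym_{R_d}(E\oplus R_d^{c-d})$ contains elements $h_1,\dots,h_c$ such that $\mathfrak n^L\subset(h_1,\dots,h_c)$ for some $L$.
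\end{theorem}

\begin{proof}
For $1\leq k\leq m+1$, let $P_{1/k}$ be the sum of $\binom{m+1}{k}$ copies of $E$ if $k$ is odd, and of $E'$ if $k$ is even. For $1\leq i\leq m$ we have $\ch_i(E')=-\ch_i(E)$. Therefore
\[
\sum_kk^i\ch_i(P_{1/k})=\Bigl(\sum_{k=1}^{m+1}(-1)^{k-1}\binom{m+1}{k}k^i\Bigr)\ch_i(E)=0,
\]
because the $(m+1)$-st difference of a polynomial of degree $\leq m$ vanishes. The Chow groups vanish for $i>m$. So $P=\bigoplus_kP_{1/k}$ is balanced.

As an ungraded module, $P=E^{2^m}\oplus(E')^{2^m-1}$, which is the sum of $E$ and a free module. Theorem \ref{sop} gives the assertion for one value of $c$. Suspension gives it for all larger values.
\end{proof}

The next theorem holds in any ambient ring.

\begin{theorem}\label{thick}
Let $A$ be a noetherian $\Q$-algebra, and $I$ an ideal with $\dim A/I\leq d$. Suppose that $I/I^2$ is a projective $A/I$-module of rank $c\geq c(d)$. Then there is an ideal $J\subset I$ with $\sqrt J=\sqrt I$ and $\mu(J/J^2)\leq c$.
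\end{theorem}

\begin{proof}
By Serre's splitting theorem, $I/I^2\cong P_0\oplus(A/I)^{c-d}$ with $P_0$ projective of rank $d$. By Forster's bound, $P_0$ has $2d$ generators. So it is the image of an idempotent $2d\times2d$ matrix.

Take $h_1,\dots,h_c$ and $L$ from Theorem \ref{universal}. The idempotent lifts to $\bar A=A/I^{2L}$, and defines a homomorphism $R_d\to\bar A$. By projectivity and Nakayama's lemma, the isomorphism above lifts to a surjection
\[
(E\oplus R_d^{c-d})\otimes_{R_d}\bar A\twoheadrightarrow I\bar A .
\]
This gives a ring homomorphism $\varphi:\Sym_{R_d}(E\oplus R_d^{c-d})\to\bar A$ with $\varphi(\mathfrak n)\bar A=I\bar A$.

Let $J\subset A$ be the inverse image of the ideal $(\varphi(h_1),\dots,\varphi(h_c))$. Then $I^L\subset J\subset I$. Hence $I^{2L}\subset J^2$, and the $\varphi(h_i)$ generate $J/J^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After a change of variables, case (1) is contained in case (2). The module $I/I^2$ is projective of rank $c$, so Theorem \ref{thick} provides an ideal $J$. It has height $c$, and so $\mu(J/J^2)=c$ by Krull's theorem. It contains a power of a monic polynomial of $I$. Finally, $c\geq d+2\geq\dim(A/J)+2$. By Theorem \ref{MKM}, $J$ is generated by $c$ elements.
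\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
A smooth closed subvariety of $\A^n_k$ is a local complete intersection, so Theorem \ref{main} applies when $n-d\geq c(d)$. Closed embeddings exist for all large $n$.
\end{proof}

\end{document}
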